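\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Almost everywhere analyticity of chord arc vortex sheets\\ of the 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a regularity theorem for the Birkhoff-Rott equation with no smallness assumption. Suppose that a solution consists of chord arc curves whose vortex strength satisfies a reverse H\"older inequality, with arbitrary constants. We show that (i) the solution is analytic near every point at which it is differentiable with nonzero tangent vector, and hence outside a closed set of measure zero. This set can be nonempty. If the strength is bounded above and below, then (ii) the singular set has Hausdorff dimension less than two in space-time, and (iii) it is empty when the curves are nearly flat on small scales, however rough the strength is. We also show that a periodic sheet which stays in this class for all times converges exponentially to the flat sheet. The proofs use the fact that the Birkhoff-Rott equation is the gradient flow of the total winding of the sheet.
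\end{abstract}

\section{Introduction}

A vortex sheet in a planar ideal fluid is a curve on which vorticity is concentrated. A sheet of positive strength $\gamma$ can be parametrized by the circulation $\Gamma$, so that $\gamma=1/|z_\Gamma|$. Its complex position $z$ then obeys the Birkhoff-Rott (BR) equation
\begin{equation}\label{BR}
\partial_t\bar z(\Gamma,t)=\frac1{2\pi i}\,\pv\int\frac{d\Gamma'}{z(\Gamma,t)-z(\Gamma',t)} .
\end{equation}
Analytic data give analytic solutions for a short time \cite{SSBF}, after which the curvature may become infinite \cite{Mo,DR,CO}. The flow continues as a weak solution of the Euler equations \cite{De}, but little is known about its shape. Bardos, Linshiz and Titi \cite{BLT} obtained such weak solutions as limits of the BR-$\alpha$ regularization, under which a Lipschitz chord arc curve stays in that class for all times. To understand the limit one needs to know how rough a solution of \eqref{BR} can be. They list as an open problem the threshold of regularity above which solutions must be analytic.

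Lebeau \cite{Le} proved analyticity for closed $C^{1,\beta}$ sheets with nonvanishing strength; see also \cite{KL}. Wu \cite{W1,W2} proved it under two hypotheses: $z(\cdot,t)$ is uniformly bi-Lipschitz, and $\log z_\Gamma$ has \emph{small} local BMO norm. To our knowledge this is the strongest earlier result; see the survey \cite{BL}. Both theorems are perturbative, since they assume that on small scales the sheet is close to a straight line of constant strength. Wu \cite[Section 4]{W1} asked whether the smallness can be removed, and whether the upper and lower bounds on the strength can be relaxed. The ellipticity of \eqref{BR} does not decide this, for there are elliptic systems in two variables with Lipschitz solutions that are nowhere $C^1$ \cite{MS}.

In this paper we remove the smallness and the pointwise bounds on the strength, and we prove analyticity outside a closed set of measure zero. We assume that the curves are chord arc and that the strength satisfies a reverse H\"older inequality, which allows it to vanish or to be unbounded. Within this class we identify the threshold exactly: differentiability at a single point, with $z_\Gamma\ne0$, implies analyticity nearby. Singular points do occur in this class. For bi-Lipschitz solutions we bound the dimension of the singular set, and we show that it is empty under a condition on the curves alone, which contains Wu's theorem. We do not settle whether it is empty for every bi-Lipschitz solution.

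The proof rests on a monotone quantity. Formally, the right-hand side of \eqref{BR} is a multiple of the derivative of the holomorphic functional
\[
\cW=\iint\log\frac{z(\Gamma)-z(\Gamma')}{\Gamma-\Gamma'}\,d\Gamma\,d\Gamma',
\qquad\text{so that}\qquad
\frac{d\cW}{dt}=4\pi i\int|z_t|^2\,d\Gamma .
\]
The real part is a multiple of the energy and is conserved. The imaginary part is the total winding of the chords, and it increases. For point vortices this structure was pointed out by Berger \cite{Be}. Point vortices can wind around each other forever, but the winding of a chord arc curve is limited by its geometry. We localize the identity and combine it with David's theorem on the Cauchy integral \cite{Da} to get a Caccioppoli inequality for large solutions. We then follow the blow-up method of partial regularity theory, as in \cite{Ev}. The dimension bound uses a porosity argument in the spirit of \cite{KM}.

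Section~\ref{sec:prelim} defines the class of solutions and collects estimates for a single curve. Section~\ref{sec:main} states and proves the regularity theorem. Section~\ref{sec:alpha} applies it to limits of BR-$\alpha$ sheets. In Section~\ref{sec:per} we determine the long time behavior of periodic sheets in our class. The Appendix contains two lemmas of linear and perturbative nature.

\section{\label{sec:prelim}Birkhoff-Rott equation on chord arc curves}

We write $I_r=(-r,r)$, $Q_r=I_r\times I_r$, $I=I_1$ and $Q=Q_1$. The mean of $f$ over an interval $K$ is $\langle f\rangle_K$, and arc length is $d\ell$. For a curve $z(\Gamma)$ we set
\[
p=z_\Gamma,\qquad s=z-\Gamma,\qquad h=\Gamma-\Gamma',\qquad \Delta f=f(\Gamma)-f(\Gamma'),\qquad m(\Gamma,\Gamma')=\Delta z/h .
\]
A locally absolutely continuous curve with $p\neq0$ a.e.\ is called \emph{$M$-admissible} if on every compact interval $K$ of its domain
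\begin{equation}\label{adm}
\langle|p|\rangle_K\le M\,|\langle p\rangle_K|,\qquad
\langle|p|\rangle_K^2\,\langle|p|^{-2}\rangle_K\le M .
\end{equation}
The first inequality is the chord arc condition, and it makes $z$ injective. The second says that on each arc the mean of $\gamma^3$ with respect to $d\ell$ is at most $M$ times the cube of the mean of $\gamma$. It holds if $\gamma$ is bounded above and below, and also for $\gamma=|\ell|^b$ with any $b>-1/3$. Constants $C,c$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $M$ unless we indicate otherwise.

Let $U=K_0\times J$ be an open rectangle. A continuous $z:U\to\mathbb C$ is an \emph{$M$-admissible solution} if every $z(\cdot,t)$ is $M$-admissible and, near each $(\Gamma_0,t_0)\in U$,
\begin{equation}\label{loc}
\partial_t\bar z=\frac1{2\pi i}\,\pv\int_K\frac{d\Gamma'}{\Delta z}+F(z,t)
\end{equation}
in the sense of distributions. Here $K\subset K_0$ is a compact interval with $\Gamma_0$ in its interior, and $F(\zeta,t)$ is bounded, measurable, and holomorphic in $\zeta$ on a disc around $z(\Gamma_0,t_0)$. The term $F$ accounts for the rest of the sheet and for any other vorticity at a distance. Thus closed curves, open arcs and periodic sheets are all included.

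A solution is \emph{$M$-bi-Lipschitz} if $|h|/M\le|\Delta z|\le M|h|$. Such curves are $M^4$-admissible. The bi-Lipschitz solutions of \cite{W1,W2} satisfy \eqref{loc} after a time dependent translation, which affects none of our conclusions.

A curve is Ahlfors regular if its length inside any disc is at most a constant times the radius. Chord arc curves have this property. We use the following theorem; see also \cite{BK}.

\begin{theorem}[David \cite{Da}]\label{david}
Let $\Sigma$ be a simple Ahlfors regular curve and $1<q<\infty$. For $f\in L^q(d\ell)$ the principal value
$\cC f(z)=\frac1{2\pi i}\pv\int_\Sigma \frac{f(\zeta)\,d\zeta}{z-\zeta}$ exists a.e. The operator $\cC$ and its maximal truncation are bounded on $L^q(d\ell)$, with norms depending only on $q$ and the regularity constant. If $\Sigma$ is a closed Jordan curve, then $\cC^2=\frac14$.
\end{theorem}

We measure the distance to the flat sheet $z=\Gamma$ by
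\[
\Psi(p)=|p^{-1}-1|^2(1+|p|),\qquad e=\int_I\Psi(p)\,d\Gamma .
\]
Notice that $\Psi(p)$ is comparable to $|p-1|^2$ near $p=1$, that $1+\Psi(p)$ is comparable to $|p|+|p|^{-2}$, and that
\begin{equation}\label{psi}
|p-1|\lesssim\Psi(p)^{1/2}+\Psi(p).
\end{equation}

\begin{lemma}\label{geom}
Let $z$ be $M$-admissible on $\bar I$ with $|\langle p\rangle_I-1|\le\frac12$. Let $\log m$ be the symmetric continuous branch on $\{\Gamma\neq\Gamma'\}$ that is principal at $(1,-1)$. There is $a=a(M)\in(0,1)$ such that
\begin{gather}
e\lesssim1,\qquad |h|^{3/2}\lesssim|\Delta z|\lesssim|h|^a,\label{g1}\\
\int_{\{\Psi(p)>\lambda\}}\Psi(p)\,d\Gamma\lesssim\lambda^{-a}e\qquad(\lambda\ge1),\label{g2}
\end{gather}
and, for each fixed $h$,
\begin{equation}\label{g3}
\int\Psi(m)\,d\Gamma\lesssim e,\qquad \int|\log m-(m-1)|\,d\Gamma\lesssim e\,\log\frac4{|h|} .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{adm}, $|p|$ and $|p|^{-2}$ have bounded integrals over $I$, so $e\lesssim1$. Moreover $|p|$ is an $A_{3/2}$ weight and $|p|^{-2}$ is an $A_3$ weight. Both are therefore doubling and satisfy reverse H\"older inequalities \cite{CF}. This gives the upper bound for $|\Delta z|$. The lower bound follows from the chord arc condition and $|K|^3\le(\int_K|p|)^2\int_K|p|^{-2}$.

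Make a Calder\'on-Zygmund decomposition of $\Psi(p)$ at a fixed height $C>\langle\Psi(p)\rangle_I$. The selected intervals have total length $O(e)$. On each of them the mean of $\Psi(p)^{1+a}$ is bounded, by the reverse H\"older inequalities. Outside them $\Psi(p)\le C$. Hence $\int_I\Psi(p)^{1+a}\lesssim e$, which gives \eqref{g2}.

Let $K$ be the interval between $\Gamma'$ and $\Gamma$, so that $m=\langle p\rangle_K$. We claim that $\Psi(m)\lesssim\langle\Psi(p)\rangle_K$. If $\langle\Psi(p)\rangle_K\le c_0$ with $c_0$ small, then \eqref{psi} gives $|m-1|\le\frac12$ and the claim. Otherwise the chord arc condition and Jensen's inequality give
\[
\Psi(m)\lesssim|m|+|m|^{-2}\lesssim\langle|p|+|p|^{-2}\rangle_K\lesssim\langle\Psi(p)\rangle_K .
\]
Integration in $\Gamma$ proves the first part of \eqref{g3}.

Let $\mathcal O$ be the union of all closed intervals with $\langle\Psi(p)\rangle_K>c_0$. By the maximal theorem $|\mathcal O|\lesssim e$. If $\Gamma\notin\mathcal O$, then $|m-1|\le\frac12$ for every interval containing $\Gamma$. So the branch is principal and $|\log m-(m-1)|\lesssim\Psi(m)$. In general, enlarge $K$ to $\bar I$ by moving one endpoint at a time. In this process $|d\arg m|\le M\,d\log\ell$, where $\ell$ is the length of the current arc. By \eqref{g1}, $|\log m|\lesssim\log(4/|h|)$. We use this and $|m-1|\lesssim1+\Psi(m)$ for $\Gamma\in\mathcal O$.
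\end{proof}

Let $\Phi(\zeta)=\log\frac{1+\zeta}{1-\zeta}$ for $|\zeta|<1$, so that $\Phi(\Gamma)=\pv\int_Id\Gamma'/h$. We set
\[
B[z]=\frac1{2\pi i}\Big(\pv\int_I\frac{d\Gamma'}{\Delta z}-\Phi(z)\Big),\qquad
B_0[z]=\frac1{2\pi i}\,\pv\int_I\Big(\frac1{\Delta z}-\frac1h\Big)d\Gamma' .
\]
Thus $B[z]$ is the conjugate velocity induced by the arc $\Sigma=z(\bar I)$ together with two flat half-lines.

\begin{lemma}\label{cauchy}
Let $z$ be as in Lemma~\ref{geom}.

(i) If $|f|\le1$, then $\frac1{2\pi i}\int_{|h|>\epsilon}f(\Gamma')\,d\Gamma'/\Delta z$ converges to $\cC(f/p)$ as $\epsilon\to0$, a.e.\ and in $L^2_{loc}(I,d\Gamma)$, with $L^2$ bounds depending only on $M$.

(ii) The function $u=1/p-1$ satisfies $\|u\|_{L^2(d\ell)}^2+\|u\|^3_{L^3(d\ell)}\lesssim e$ and $\int_I|\cC u|^2d\Gamma\lesssim e$.

(iii) If $\|s\|_\infty\le\frac1{100}$, then $B[z]$, $B_0[z]$ and $\cC u$ differ by $O(\|s\|_\infty)$ on $I_{3/4}$.
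\end{lemma}

\begin{proof}
(i) Let $r=|z(\Gamma+\epsilon)-z(\Gamma)|$. By doubling and the chord arc condition, $|\Delta z|$ is comparable to $r$ on the symmetric difference of $\{|h|>\epsilon\}$ and $\{|\Delta z|>r\}$. So the two truncations differ by at most a constant times the maximal function of $\gamma$ on $\Sigma$. Where $p(\Gamma)\ne0$ exists, the symmetric difference has measure $o(\epsilon)$ and the two truncations have the same limit. Now $\gamma\in L^3(d\ell)$ and $d\Gamma=\gamma\,d\ell$, so $L^3(d\ell)\subset L^2(d\Gamma)$. Theorem~\ref{david} and dominated convergence give the claim.

(ii) We have $\Psi(p)\,d\Gamma=|u|^2(1+\gamma)\,d\ell$ and $|u|\le1+\gamma$, which gives the first bound. Since $\gamma\le1+|u|$,
\[
\int_I|\cC u|^2d\Gamma\le\|\cC u\|_{L^2(d\ell)}^2+\|\cC u\|^2_{L^3(d\ell)}\|u\|_{L^3(d\ell)}\lesssim e.
\]

(iii) Clearly $\Phi(z)-\Phi(\Gamma)=O(|s|)$. Where $p(\Gamma)\neq0$ exists, direct integration gives
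\begin{equation}\label{one}
\pv\int_I\frac{p(\Gamma')\,d\Gamma'}{\Delta z}=\Phi(\Gamma)+\log m(\Gamma,-1)-\log m(1,\Gamma).
\end{equation}
Indeed, the inner boundary term $\log m(\Gamma+\epsilon,\Gamma)-\log m(\Gamma,\Gamma-\epsilon)$ tends to zero, because $m$ is close to $p(\Gamma)$ on all short intervals containing $\Gamma$. The two logarithms in \eqref{one} are $O(\|s\|_\infty)$.
\end{proof}

Part (i), after rescaling, shows that \eqref{loc} makes sense and that admissible solutions have $z_t\in L^2_{loc}(U)$. It also justifies the usual symmetrized weak form of the singular integral.

\section{\label{sec:main}Analyticity of chord arc vortex sheets}

We call a point of $U$ \emph{regular} if in a neighborhood of it $z_\Gamma$ is continuous and nonzero, and $|\partial_\Gamma^kz|\le A^{k}k!$ for some $A$ and all $k\ge1$. There the curve and its strength are real analytic at each time. The remaining points form the relatively closed \emph{singular set} $S$.

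\begin{theorem}\label{main}
Let $M\ge1$ be arbitrary.

(i) Let $z$ be an $M$-admissible solution. A point $(\Gamma_0,t_0)$ is regular if and only if there is $P\ne0$ with
\begin{equation}\label{diff}
z(\Gamma,t)-z(\Gamma_0,t)=P(\Gamma-\Gamma_0)+o(|\Gamma-\Gam_0|+|t-t_0|).
\end{equation}
The set $S$ has measure zero. In particular, at almost every time the sheet is analytic outside a closed set of zero length.

(ii) If $z$ is $M$-bi-Lipschitz, then $S$ has Hausdorff dimension at most $2-c(M)<2$.

(iii) There is $\kappa(M)>0$ with the following property. If $z$ is $M$-bi-Lipschitz, and all arcs $z(K,t)$ with $K\times\{t\}$ in some neighborhood of $(\Gamma_0,t_0)$ have length at most $1+\kappa$ times their chord, then $(\Gamma_0,t_0)$ is regular.
\end{theorem}

For bi-Lipschitz curves, a small local BMO norm of $\log z_\Gamma$ implies the hypothesis of (iii). So (iii) contains Wu's theorem, and it places no condition on the oscillation of the strength.

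We remark that the set $S$ in (i) cannot be dispensed with. Let $z=(2\Gamma)^{1/2}$, with $z=i|2\Gamma|^{1/2}$ for $\Gamma<0$. This is an admissible curve with a right angle. The function equal to $-\zeta/2$ in the first quadrant and to $\zeta/2$ outside it has jump $1/z_\Gamma$ and mean value zero on the curve. Hence $z$ is a steady solution of \eqref{loc}, singular on $\Gamma=0$. Logarithmic spirals are other known chord arc sheets with a singular point; see \cite{KL}.

The proof has four steps. First we show that the velocity of a curve controls its distance to the flat sheet. Next we use the winding to control the velocity. In the third step we iterate the resulting inequality over scales, and in the last we deduce the theorem.

Throughout, the equation is understood modulo functions of $t$. That is, $\partial_t\bar z=w$ means $\partial_t\Delta\bar z=\Delta w$. A \emph{normalized solution} is a continuous $z$ on $\bar Q$ with $M$-admissible slices such that $z(0,t)=0$, $|s|\le\frac1{100}$, and
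\begin{equation}\label{norm}
\partial_t\bar z=w:=B[z]+G,\qquad G(0,t)=0,\qquad |\Delta G|\le L(t)\,|\Delta z|\qquad\text{on }I_{3/4}\times I ,
\end{equation}
with $L\in L^2(I)$. We take $L=L_z$ to be the least such function, and we define the \emph{excess}
\[
\cE(z)=\int_I\big(e(t)+L(t)^2\big)\,dt .
\]
The norm $\|s\|_\infty$ is taken in $\Gamma\in I$ at a fixed time.

\subsection{Step 1. Coercivity of the velocity.}

\begin{lemma}\label{coer}
Let $z$ be $M$-admissible on $\bar I$ with $\|s\|_\infty\le\frac1{100}$. For every $\eta>0$,
\[
\int_{I_{1/4}}\Psi(p)\,d\Gamma\le\eta e+C_\eta\Big(\int_{I_{1/2}}|B[z]|^2d\Gamma+\|s\|_\infty^2\Big).
\]
\end{lemma}

\begin{proof}
Take the maximal subarc of $\Sigma$ through $z(0)$ inside the disc $|\zeta|<\frac34$, and close it by an arc of the boundary circle. This gives a Jordan curve $\Sigma'$ with regularity constant $C$. Let $\psi$ be a smooth cutoff, equal to $1$ for $|\zeta|\le0.3$ and to $0$ for $|\zeta|\ge0.45$. The curves $\Sigma$ and $\Sigma'$ coincide on its support. Since $\cC^2=\frac14$ on $\Sigma'$,
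\[
\|\psi u\|_{L^2(\Sigma,d\ell)}\lesssim\|\cC(\psi u)\|_{L^2(\Sigma',d\ell)} .
\]
At a point $\xi\in\Sigma'$ we have
\[
\cC(\psi u)(\xi)=\psi(\xi)\,\cC u(\xi)+\frac1{2\pi i}\int_\Sigma k(\xi,\zeta)\,u\,d\zeta,\qquad k(\xi,\zeta)=\frac{\psi(\zeta)-\psi(\xi)}{\xi-\zeta}.
\]
Here $|k|\lesssim1$ and $|\nabla_\zeta k|\lesssim|\xi-\zeta|^{-1}$. Split $k$ smoothly at $|\xi-\zeta|\sim\nu$, where $0<\nu<1$. By Schur's test the near part contributes $O(\nu e^{1/2})$ in $L^2$. In the far part we write $u\,d\zeta=-s_\Gamma\,d\Gamma$ and integrate by parts, which gives $O(\nu^{-1}\|s\|_\infty)$. Therefore
\begin{equation}\label{c1}
\int|\psi u|^2d\ell\lesssim\int|\psi\,\cC u|^2d\ell+\nu^2e+\nu^{-2}\|s\|^2_\infty .
\end{equation}

It remains to pass between $d\ell$ and $d\Gamma$. Where $\Psi(p)\le\lambda$, these measures are comparable with a constant $C_\lambda$. By \eqref{g2}, the rest of $\Sigma$ has length $O(\lambda^{-a}e)$. On that part we use H\"older's inequality and $\|\cC u\|^3_{L^3(d\ell)}\lesssim e$. This gives
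\begin{equation}\label{c2}
\int|\psi\,\cC u|^2d\ell\le C_\lambda\int_{I_{1/2}}|\cC u|^2d\Gamma+C\lambda^{-a/3}e .
\end{equation}
Similarly, \eqref{g2} at a level $\mu$ gives
\begin{equation}\label{c3}
\int_{I_{1/4}}\Psi(p)\,d\Gamma\le C_\mu\int|\psi u|^2d\ell+C\mu^{-a}e .
\end{equation}
We choose $\mu$ large, then $\lambda$ large and $\nu$ small, and apply Lemma~\ref{cauchy}(iii).
\end{proof}

\subsection{Step 2. Growth of the winding.}

\begin{proposition}\label{cacc}
For every normalized solution and every $\eta>0$,
\begin{equation}\label{caccio}
\iint_{Q_{1/4}}\Psi(p)\le\eta\iint_Q\Psi(p)+C_\eta\int_I\big(\|s\|_\infty^2+L^2\big)\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(I_{3/4})$ be a cutoff equal to $1$ on $I_{1/2}$. Define the local winding
\[
\Theta(t)=\Im\iint\chi(\Gamma)\chi(\Gamma')\,\big(\log m-(m-1)\big)\,d\Gamma\,d\Gamma' .
\]
We claim that for $0<\nu<1$
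\begin{equation}\label{w1}
|\Theta|\lesssim\nu\log(4/\nu)\,e+\nu^{-2}\|s\|_\infty^2 .
\end{equation}
If $\|s\|_\infty>\nu/4$, this follows from $|\Theta|\lesssim e\lesssim1$. Otherwise we use \eqref{g3} for $|h|<\nu$. For $|h|\ge\nu$ we have $|m-1|\le2\|s\|_\infty/\nu\le\frac12$, so the branch is principal and the integrand is $O(|m-1|^2)$.

Let $\Theta_\epsilon$ be the same integral over $|h|>\epsilon$. For a.e.\ pair $(\Gamma,\Gamma')$ the chord $\Delta z$ is nonzero and absolutely continuous in $t$, and our branch of $\log m$ is continuous in $t$. Hence
\[
\partial_t\big(\log m-(m-1)\big)=\Delta\bar w\,\Big(\frac1{\Delta z}-\frac1h\Big).
\]
Both factors are antisymmetric, so
\[
\Theta_\epsilon'=2\Im\int\chi(\Gamma)\,\bar w(\Gamma)\int_{|h|>\epsilon}\chi(\Gamma')\Big(\frac1{\Delta z}-\frac1h\Big)d\Gamma'\,d\Gamma .
\]
By \eqref{g3} and Lemma~\ref{cauchy}(i) we may let $\epsilon\to0$. Thus $\Theta$ is absolutely continuous, and
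\[
\Theta'=4\pi\Re\int\chi\bar w\,\big(\chi B_0[z]+R\big)\,d\Gamma,\qquad
R(\Gamma)=-\frac1{2\pi i}\int_I\frac{\Delta\chi}h\Big(\frac1m-1\Big)d\Gamma' .
\]
To estimate $R$, we use Minkowski's inequality, \eqref{g3} and $|1/m-1|^2\le\Psi(m)$ for $|h|<\nu$. For $|h|\ge\nu$ we use $|1/m-1|=|\Delta s|/|\Delta z|$ and \eqref{g1}. This gives
\[
\|R\|_{L^2(I)}\lesssim\nu e^{1/2}+\nu^{-3/2}\|s\|_\infty .
\]
Since $B_0[z]=w+O(\|s\|_\infty+L)$ on $I_{3/4}$, we obtain
\[
\Theta'\ge2\pi\int\chi^2|w|^2d\Gamma-C\big(\nu^2e+\nu^{-3}\|s\|_\infty^2+L^2\big).
\]
Multiply by a cutoff in time, integrate by parts and use \eqref{w1}. The result is
\[
\int_{I_{1/4}}\int_{I_{1/2}}|B[z]|^2\,d\Gamma\,dt\lesssim\nu\log(4/\nu)\int_Ie\,dt+\nu^{-3}\int_I\big(\|s\|_\infty^2+L^2\big)\,dt .
\]
We insert this in Lemma~\ref{coer}, applied with $\eta/2$, and then choose $\nu$ small.
\end{proof}

\subsection{Step 3. Decay of the excess.}

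For a center $(\Gamma_0,t_0)$, a radius $r>0$ and a complex number $P\ne0$, set
\[
z^{r,P}(\Gamma,t)=\frac{z(\Gamma_0+r\Gamma,\,t')-z(\Gamma_0,\,t')}{rP},\qquad t'=t_0+r|P|^2t .
\]
This transformation preserves \eqref{adm}, and it preserves \eqref{BR} modulo functions of $t$. In this step the center is the origin unless we say otherwise. Notice that $(z^{r,P})^{r',P'}=z^{rr',PP'}$.

Let $z$ be normalized, $\tau\le\frac14$ and $|P-1|\le\frac1{100}$. Suppose that
\begin{equation}\label{sep}
|z(\Gamma,t')-P\Gamma|\le\tfrac1{20}\max(|\Gamma|,\tau)\qquad\text{for }\Gamma\in I,\ |t'|\le\tau|P|^2 .
\end{equation}
We have $P\int_{\tau<|\Gamma'|<1}d\Gamma'/(\zeta-P\Gamma')=\Phi(\zeta/P)-\Phi(\zeta/(\tau P))$. It follows that $z^{\tau,P}$ satisfies \eqref{norm} with $G$ replaced, up to a function of $t$, by
\begin{equation}\label{newG}
PG(\tau\Gamma,t')+\frac P{2\pi i}\bigg[\int_{\tau<|\Gamma'|<1}\Big(\frac1{\zeta-z(\Gamma',t')}-\frac1{\zeta-P\Gamma'}\Big)d\Gamma'+\frac{\Phi(\zeta/P)}P-\Phi(\zeta)\bigg]_{\zeta=z(\tau\Gamma,t')} .
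\end{equation}
By \eqref{sep} the bracket is holomorphic for $|\zeta|<0.9\tau$, and it is evaluated where $|\zeta|\le0.81\tau$. Differentiating it gives
\begin{equation}\label{newL}
L_{z^{\tau,P}}(t)\lesssim\tau\Big(L_z(t')+|P-1|+\int_{\tau<|\Gamma|<1}\frac{|z(\Gamma,t')-P\Gamma|}{|\Gamma|^3}\,d\Gamma\Big).
\end{equation}

\begin{lemma}\label{decay}
There are $\tau\in(0,\frac14)$ and $\varepsilon_0>0$, depending on $M$, with the following property. If $z$ is normalized and $\cE(z)\le\varepsilon_0$, then there is $P$ with $|P-1|\lesssim\cE(z)^{1/2}$ such that $z^{\tau,P}$ is normalized and $\cE(z^{\tau,P})\le\tau^{1/2}\cE(z)$.
\end{lemma}

\begin{proof}
If $\cE(z)=0$, take $P=1$. Let $z_n$ be any sequence of normalized solutions with $0<\varepsilon_n^2=\cE(z_n)\to0$. We shall find a subsequence and a number $|\beta|\le C$ such that, with $P_n=1+\varepsilon_n\beta$ and for each $\tau=4^{-k}$, $k\ge2$, the solutions $z_n^{\tau,P_n}$ are normalized for large $n$ and
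\begin{equation}\label{goal}
\limsup_n\varepsilon_n^{-2}\,\cE(z_n^{\tau,P_n})\le C\tau .
\end{equation}
Since $C$ depends only on $M$, the lemma then follows by contradiction, for any such $\tau$ with $C\tau<\tau^{1/2}$.

\emph{Compactness.} By \eqref{psi} and $s_n(0,t)=0$ we have $\|s_n\|_\infty^2\lesssim e_n$. By Lemma~\ref{cauchy}, $\|w_n\|_{L^2(I_{3/4}\times I)}\lesssim\varepsilon_n$. For a mollifier $\rho_\nu$ of radius $\nu<\frac14$, and for $|\Gamma|\le\frac12$, put
\[
s_n^\nu(\Gamma,t)=\int\big(s_n(\Gamma+y,t)-s_n(y,t)\big)\rho_\nu(y)\,dy .
\]
For fixed $\nu$, the equation shows that $s_n^\nu/\varepsilon_n$ is bounded in $H^1(I;C^1(\bar I_{1/2}))$. By \eqref{g1} and \eqref{psi},
\[
|s_n-s_n^\nu|\lesssim\min\big(\nu^a,\,(\nu e_n)^{1/2}+e_n\big),\qquad\text{so that}\qquad|s_n-s_n^\nu|^2\lesssim\nu^ae_n .
\]
It follows that $s_n\to0$ uniformly on $I_{1/2}\times I$. It also follows that a subsequence of $s_n/\varepsilon_n$ converges to some $\sigma$, strongly in $L^2(I;C(\bar I_{1/2}))$ and weakly in $L^2(Q)$. By \eqref{psi}, $\partial_\Gamma s_n/\varepsilon_n$ is the sum of a function bounded in $L^2(Q)$ and a function tending to zero in $L^1(Q)$. Hence $\|\sigma\|_{L^2(Q)}+\|\sigma_\Gamma\|_{L^2(Q)}\le C$.

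\emph{The limit equation.} Since $|(1/m-1)+(m-1)|\le\Psi(m)$, estimate \eqref{g3} gives, for $\varphi\in C_c^\infty(I_{1/2})$,
\[
\int\varphi\,B_0[z_n]\,d\Gamma=\frac1{4\pi i}\iint_{I\times I}\frac{\Delta\varphi}h\Big(\frac1{m_n}-1\Big)
=\frac i{4\pi}\iint_{I\times I}\frac{\Delta\varphi\,\Delta s_n}{h^2}+O(\|\varphi'\|_\infty e_n).
\]
Also $B[z_n]-B_0[z_n]=is_n/(\pi(1-\Gamma^2))+O(e_n)$ on $I_{1/2}$. The linear terms add up to $\frac i2|D|s_n$, where $s_n$ is extended by zero outside $I$ and $|D|f=\frac1\pi\pv\int_\R h^{-2}\Delta f\,d\Gamma'$. Passing to weak limits of $G_n/\varepsilon_n$ and $L_n/\varepsilon_n$, we get
\[
\partial_t\bar\sigma=\tfrac i2|D|\sigma+G_\infty\quad\text{on }I_{1/2}\times I,\qquad \|\partial_\Gamma G_\infty\|_{L^2_tL^\infty_\Gamma}\le1 ,
\]
modulo functions of $t$. By Lemma~\ref{linear}, $\sigma_\Gamma$ has norm at most $C$ in $C^{1/2}(Q_{1/4})$. Set $\beta=\sigma_\Gamma(0,0)$. Since $\sigma(0,t)=0$,
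\begin{equation}\label{taylor}
|\sigma-\beta\Gamma|\lesssim|\Gamma|\,(|\Gamma|+|t|)^{1/2}\qquad\text{on }Q_{1/4}.
\end{equation}

\emph{Return to $z_n$.} Fix $\tau=4^{-k}$ and let $Z_{n,k}=z_n^{\tau,P_n}$. For large $n$, the uniform convergence of $s_n$ on $I_{1/2}\times I$ and the bound $|s_n|\le\frac1{100}$ give \eqref{sep}, and $Z_{n,k}$ is normalized. By the strong convergence and \eqref{taylor},
\[
\limsup_n\varepsilon_n^{-2}\int_I\|Z_{n,k}-\Gamma\|_\infty^2\,dt\lesssim\tau .
\]
In \eqref{newL} we treat $\tau<|\Gamma|<\frac14$ in the same way, and we bound the rest of the integral by $C(\|s_n\|_\infty+\varepsilon_n)$. This gives
\[
\limsup_n\varepsilon_n^{-2}\int_IL_{Z_{n,k}}^2\,dt\lesssim\tau+\tau^2\Big(\int_\tau^{1/4}\Gamma^{-3/2}d\Gamma\Big)^2\lesssim\tau .
\]
Let $A_k=\limsup_n\varepsilon_n^{-2}\iint_Q\Psi(\partial_\Gamma Z_{n,k})$. Since $\Psi(p/P)\lesssim\Psi(p)+|P-1|^2$ for $P$ near $1$, we have $A_2\le C$. Proposition~\ref{cacc}, applied to $Z_{n,k}$ with $\eta=1/128$, yields $A_{k+1}\le\frac18A_k+C4^{-k}$. Hence $A_k\lesssim4^{-k}$, and \eqref{goal} follows.
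\end{proof}

We can now show that closeness to a flat sheet, in the uniform norm and at one scale, is enough for regularity.

\begin{proposition}\label{eps}
For every $\Lambda$ there is $\delta=\delta(M,\Lambda)>0$ with the following property. If $z$ is normalized, $|s|\le\delta$ and $L\le\Lambda$, then $z_\Gamma\in C^{1/4}_{loc}(Q_{1/2})$ and $|z_\Gamma-1|\le\frac12$ on $Q_{1/2}$.
\end{proposition}

\begin{proof}
Take any center $x_0\in Q_{1/2}$ and let $Z=z^{1/4,1}$. Then $|Z-\Gamma|\le8\delta$. Also $L_Z\lesssim\Lambda+1$, because the discarded part of the sheet lies at a distance at least $c$ from $Z(I_{3/4},t)$. If $\delta\ll r\le\frac14$, then $Z^{r,1}$ is normalized, and by \eqref{newL}
\[
|Z^{r,1}-\Gamma|+L_{Z^{r,1}}\lesssim r(\Lambda+1)+\delta/r .
\]
The same holds at the radius $r/4$. By \eqref{caccio} and $e\lesssim1$,
\[
\cE(Z^{r/4,1})\le C\eta+C_\eta\big(r(\Lambda+1)+\delta/r\big)^2 .
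\]
Choosing $\eta$, then $r$, then $\delta$, we make this smaller than any prescribed $\varepsilon\le\varepsilon_0$.

Now iterate Lemma~\ref{decay}. We obtain numbers $P_k$ with $P_0=1$ and
\[
|P_{k+1}/P_k-1|\lesssim\tau^{k/4}\varepsilon^{1/2},\qquad\cE(Z^{\tau^kr/4,P_k})\le\tau^{k/2}\varepsilon .
\]
For small $\varepsilon$, all $P_k$ and their limit $P(x_0)$ lie within $\frac12$ of $1$. By \eqref{psi}, the mean of $|z_\Gamma-P(x_0)|$ over $x_0+Q_\rho$ is at most $C(M,\Lambda)\rho^{1/4}$ for small $\rho$, uniformly in $x_0$. By Campanato's criterion $z_\Gamma$ agrees a.e.\ with a $C^{1/4}$ function. Since $z$ is continuous, this function is the classical derivative at every time.
\end{proof}

For a solution of \eqref{loc}, Lemma~\ref{analytic} shows that the points covered by Proposition~\ref{eps} are regular.

\subsection{Step 4. Proof of Theorem \ref{main}.}

(i) Regular points clearly satisfy \eqref{diff}. Conversely, assume \eqref{diff}. For small $R$ the function $Z=z^{R,P}$ satisfies
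\[
|Z(\Gamma,t)-\Gamma|\le\rho\,\omega(\rho),\qquad\rho=\max(|\Gamma|,|t|),
\]
where $\omega\le\frac1{100}$ is increasing and $\omega(0+)=0$. Moreover $L_Z$ is bounded, since $F$ is holomorphic and the rest of the arc in \eqref{loc} stays at a positive distance. So $Z$ is normalized, and \eqref{sep} holds for it with $P=1$ and all $\tau$. By \eqref{newL},
\begin{equation}\label{small}
|Z^{\tau,1}-\Gamma|+L_{Z^{\tau,1}}\lesssim\omega(\tau)+\tau\sup L_Z+\tau\int_\tau^1\omega(\rho)\rho^{-2}d\rho\longrightarrow0\qquad(\tau\to0).
\end{equation}
Proposition~\ref{eps} and Lemma~\ref{analytic} show that the point is regular.

Next we show that \eqref{diff} holds a.e. Since $z_t,z_\Gamma\in L^1_{loc}(U)$, almost every point is a Lebesgue point of both, with $P=z_\Gamma\ne0$. At such a point let $D_r(\Gamma,\Gamma',t)=\Delta z^{r,P}-h$. As $r\to0$, both $D_r$ and $\partial_tD_r$ tend to zero in $L^1(I_2\times I_2\times I)$. Hence $D_r(\cdot,\cdot,t)\to0$ in $L^1(I_2\times I_2)$, uniformly in $t$. In particular, for small $r$ and each $t$ there are $\Gamma\in(1,2)$ and $\Gamma'\in(-2,-1)$ with $|\Delta z^{r,P}|\le5$. So the arc $z^{r,P}(I,t)$ has length at most $5M$. By the reverse H\"older inequality, the functions $z^{r,P}(\cdot,t)$ are uniformly H\"older continuous on $I$. Therefore $D_r\to0$ uniformly on $I\times I\times I$, which is \eqref{diff}. The last assertion of (i) follows from Fubini's theorem.

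(ii) Consider rescalings $z^{r,P}$ of an $M$-bi-Lipschitz solution, with $1/M\le|P|\le M$ and centers in a compact subset of $U$. The distant part of the sheet induces a velocity whose difference quotients are bounded by a multiple of $\int_{|\Gamma'|>1}|\Gamma'|^{-2}d\Gamma'$. The contribution of $F$ tends to zero with $r$. So for small $r$ two facts hold. First, $L\le\Lambda(M)$ whenever $z^{r,P}$ is normalized. Second, by Theorem~\ref{david} with $q=4$, the function $z^{r,1}$ minus its mean over $I$ has norm at most $C$ in $W^{1,4}(Q)$.

We claim that there is $c_1(M)>0$ such that each of these small squares $x_0+Q_r$ contains a square of side $c_1r$ disjoint from $S$. Otherwise, take a sequence of counterexamples with $c_1\to0$, rescale them to $Q$ and subtract their means. A subsequence converges uniformly to some $Z\in W^{1,4}(Q)$ that is $M$-bi-Lipschitz in $\Gamma$. Functions in $W^{1,4}(Q)$ are differentiable a.e. So at some center, and for some $\rho$ and $P$, we have $|Z^{\rho,P}-\Gamma|\le\delta/2$ on $Q$, with $\delta$ from Proposition~\ref{eps}. That proposition then applies to all late terms of the sequence, and gives a regular square of fixed size. This is a contradiction.

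Thus, for some $N=N(M)$, if a small square is divided into $N^2$ equal squares, at least one of them misses $S$. Iterating, we get $\dim S\le\log(N^2-1)/\log N<2$.

(iii) Suppose that there are counterexamples with $\kappa_n\to0$. Rescale each about its singular point, with $P=1$ and a sufficiently small radius. We obtain solutions $Z_n$ on squares that exhaust $\R^2$, with the contribution of $F$ tending to zero. As in (ii), a subsequence converges locally uniformly to an $M$-bi-Lipschitz $Z$ with $Z(0,t)=0$. For $\varphi\in C_c^\infty(\R)$ of mean zero and for large $R$,
\[
\frac d{dt}\int\varphi\,\bar Z_n\,d\Gamma=\frac1{4\pi i}\iint_{I_R\times I_R}\frac{\Delta\varphi}{\Delta Z_n}+O_\varphi(1/R)+o(1).
\]
Hence $Z$ solves \eqref{BR} modulo functions of $t$.

Since $\kappa_n\to0$, each slice of $Z$ is a straight line. So $Z=e^{i\theta(t)}X(\Gamma,t)$, with $X$ real and increasing in $\Gamma$. Almost all chords are absolutely continuous in $t$, and hence so is $\theta$. Let $H$ be the Hilbert transform in the variable $X$. The equation becomes
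\[
X_t-i\theta'X=-\tfrac i2H\gamma\qquad\text{modulo functions of }t .
\]
Its real part shows that $X$ is independent of $t$. Since $\gamma$ is bounded, $H\gamma$ belongs to BMO, which contains no nonconstant affine function. So the imaginary part gives $\theta'=0$ and shows that $\gamma$ is constant. Thus $Z=P\Gamma$. Proposition~\ref{eps} now applies to $Z_n^{1,P}$ for large $n$, which is a contradiction. \qed

\section{\label{sec:alpha}Limits of Birkhoff-Rott-$\alpha$ sheets}

In complex notation the BR-$\alpha$ equation on a bounded interval $K_*$ is
\[
\partial_t\bar z=\frac1{2\pi i}\int_{K_*}b\Big(\frac{|\Delta z|}\alpha\Big)\frac{d\Gamma'}{\Delta z},\qquad b(r)=1-rK_1(r),
\]
where $K_1$ is the modified Bessel function. We have $0\le b\le1$ and $b(\infty)=1$. Fix a bi-Lipschitz initial curve, and let $z^\alpha$ be the global solution constructed in \cite{BLT}. The bounds obtained there depend on $\alpha$. The next result shows that wherever they do not degenerate, the limit is analytic almost everywhere. The sheet may roll up elsewhere.

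\begin{proposition}
Let $U=K_0\times J$ be an open rectangle with $K_0\subset K_*$. Suppose that, along a sequence $\alpha\to0$,
\[
|z^\alpha_\Gamma(\Gamma,t)|\le M,\qquad|\Delta z^\alpha|\ge|h|/M\qquad\text{for }(\Gamma,t)\in U,\ \Gamma'\in K_* .
\]
Then a subsequence converges locally uniformly on $U$ to a solution of \eqref{loc}. This solution is regular outside a relatively closed set of dimension at most $2-c(M)$.
\end{proposition}

\begin{proof}
The integral $\int_{K_*}|z^\alpha|^2d\Gamma$ is conserved, so $z^\alpha$ is bounded on $U$. For $\varphi\in C_c^\infty(K_0)$, symmetrization gives $|\frac d{dt}\int\varphi\bar z^\alpha|\le C(M,K_*)\|\varphi'\|_\infty$. Together with the Lipschitz bound, this gives local equicontinuity.

Fix $(\Gamma_0,t_0)\in U$ and a compact interval $K\subset K_0$ around $\Gamma_0$. The symmetrized integral over $K\times K$ passes to the limit by dominated convergence. For $t$ near $t_0$, the part of the sheet outside $K$ stays away from a fixed disc around the limit of $z^\alpha(\Gamma_0,t_0)$. On this disc its conjugate velocity differs by $o(1)$ from uniformly bounded holomorphic functions. A weak-$*$ limit of these functions is the term $F$ in \eqref{loc}. Now apply Theorem~\ref{main}(ii).
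\end{proof}

\section{\label{sec:per}Long time behavior of periodic vortex sheets}

Duchon and Robert \cite{DR} constructed small global solutions that converge to the flat sheet. Here we show that every global admissible periodic solution behaves in this way, whatever its size. For an admissible curve with $z(\Gamma+2\pi)=z(\Gamma)+2\pi$, define
\[
\cW=\int_0^{2\pi}\!\!\int_\R\big(\log m-(m-1)\big)\,d\Gamma'\,d\Gamma ,
\]
with the branch of $\log m$ that tends to zero as $|h|\to\infty$. The principal value in \eqref{BR} is now taken at infinity as well.

\begin{theorem}\label{per}
Let $z$ be a continuous periodic solution of \eqref{BR} on $\R\times[0,T)$, $T\le\infty$, whose slices are $M$-admissible. Then $\Re\cW$ is constant, $\Im\cW$ is nondecreasing, and
\begin{equation}\label{life}
|\Re\cW(0)|+\max\{\Im\cW(0),0\}\le C\exp(-cT).
\end{equation}
If $T=\infty$, then $|z-\Gamma-z_\infty|\le C\exp(-ct)$ for a constant $z_\infty$, and all points with $t\ge C$ are regular. An $M$-admissible periodic solution defined for all $t\in\R$ is a translate of the flat sheet $z=\Gamma$.
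\end{theorem}

Thus, if the left side of \eqref{life} is positive, the sheet violates \eqref{adm} for any given $M$ within a time that is logarithmic in that quantity.

\begin{proof}
Let $e$ now be the integral of $\Psi(p)$ over a period. Then $|\Delta s|^2\lesssim e\lesssim1$. So there is $N=N(M)\ge2\pi$ such that the integrand of $\cW$ is $O(e/h^2)$, with the principal branch, for $|h|\ge N$. For $|h|<N$ we use Lemma~\ref{geom} on an interval of length $4N$, rescaled to $I$. This gives $|\cW|\lesssim e\lesssim1$. Truncating to $\epsilon<|h|<1/\epsilon$ and arguing as in Proposition~\ref{cacc}, we find that $\cW$ is absolutely continuous and
\[
\cW'=4\pi i\int_0^{2\pi}|w|^2d\Gamma,\qquad w=\partial_t\bar z .
\]

The computation in \eqref{one} gives $\pv\int_\R p(\Gamma')\,d\Gamma'/\Delta z=0$. Hence $w=\frac1{4\pi i}\pv\int u(\zeta)\cot\frac{z-\zeta}2\,d\zeta$, where the integral is over one period. Also $\int u\,d\zeta=0$. Under the change of variables $\xi=\exp(iz)$, $\xi'=\exp(i\zeta)$,
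\[
\frac12\cot\frac{z-\zeta}2\,d\zeta=\Big(\frac1{\xi-\xi'}+\frac1{2\xi'}\Big)d\xi' .
\]
So $w=\cC u$ on the image of the sheet, which is a Jordan curve with regularity constant $C$. Theorem~\ref{david} gives $\|u\|_{L^2(d\ell)}\lesssim\|w\|_{L^2(d\ell)}$ and $\|w\|^3_{L^3(d\ell)}\lesssim e$. As in \eqref{c2} and \eqref{c3}, it follows that $e\le\frac12e+C\int_0^{2\pi}|w|^2d\Gamma$.

Write $\cW=E+i\Theta$. We have shown that $E$ is constant and
\[
\Theta'\gtrsim e\gtrsim|E|+|\Theta|,\qquad|E|+|\Theta|\le C .
\]
If $\Theta(t_1)\ge0$, then $|E|+\Theta$ grows exponentially forward in time from $t_1$. If $\Theta(t_1)\le0$, then $|E|-\Theta$ grows exponentially backward in time. For finite $T$, the choices $t_1=0$ and $t_1=T/2$ prove \eqref{life}, and the case $T=\infty$ follows. For a solution defined on all of $\R$ we get $\Theta\equiv0$, and so $e=0$.

If $T=\infty$, then $-C\exp(-ct)\le\Theta\le0$. Hence $\int_t^\infty(e+\|w\|_{L^2(d\Gamma)}^2)\,dt'\lesssim\exp(-ct)$. The mean $z_\infty$ of $s$ is conserved, so $s-z_\infty$ decays exponentially in $L^2$. By the H\"older bound in \eqref{g1}, it also decays exponentially in the uniform norm. Proposition~\ref{eps} and Lemma~\ref{analytic} give regularity for $t\ge C$.
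\end{proof}

\section*{Appendix}
\setcounter{section}{1}\setcounter{theorem}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{\Alph{section}}

Let $\cL y=\partial_t\bar y-\frac i2|D|y$. If $y=(1+i)y_1+(1-i)y_2$ with $y_1,y_2$ real, then
\[
\cL y=(1-i)\big(\partial_t+\tfrac12|D|\big)y_1+(1+i)\big(\partial_t-\tfrac12|D|\big)y_2 .
\]
We define $\cL^{-1}$ on $\R\times I$ by Duhamel's formula with the Poisson kernel, solving for $y_1$ forward from $t=-1$ and for $y_2$ backward from $t=1$. Then $y=\cL^{-1}\cL y$ for $y$ compactly supported in $\R\times I$.

\begin{lemma}\label{linear}
Let $\sigma,\sigma_\Gamma\in L^2(Q)$, and extend $\sigma$ by zero for $|\Gamma|>1$. Suppose that $\cL\sigma_\Gamma=f$ on $I_{1/2}\times I$, with $f\in L^2_tL^\infty_\Gamma$. Then the $C^{1/2}(Q_{1/4})$ norm of $\sigma_\Gamma$ is at most a constant times the sum of these three norms.
\end{lemma}

\begin{proof}
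Let $q=\sigma_\Gamma\in L^2_tH^{-1}(\R)$, and let $\chi\in C_c^\infty(I_{1/2}\times I)$ be real. Then
\[
\cL(\chi q)=\chi f+\chi_t\bar q+\tfrac i2[\chi,|D|]q .
\]
The commutator has order zero, and its kernel is smooth off the diagonal. So the right side is in $L^2$, and Plancherel's theorem gives $\chi q\in H^1(\R^2)$. With this information, and for a cutoff of smaller support, the right side is in $L^2_tL^\infty_\Gamma$. A shift of size $d$ in space or time changes the Poisson kernel at time $t$ by $O(\min(1,d/t))$ in $L^1(\R)$. This function of $t$ has $L^2$ norm $O(d^{1/2})$. Duhamel's formula and the Cauchy-Schwarz inequality finish the proof.
\end{proof}

The last lemma is a local form of the theorems of Lebeau and Wu. We prove it by the parameter trick of Angenent \cite{An}.

\begin{lemma}\label{analytic}
Let $z$ be an admissible solution. If $z_\Gamma$ is of class $C^{1/4}$ and nonzero near a point, then this point is regular.
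\end{lemma}

\begin{proof}
Let $P$ be the value of $z_\Gamma$ at the point, and let $Z=z^{r,P}$. As $r\to0$ we have $Z\to\Gamma$ in $L^\infty_tC^{1,1/4}(\bar I)$. By \eqref{newG} and the estimate \eqref{small}, the forcing in \eqref{norm} has the form $g(Z,t)$, where $g(\zeta,t)$ is holomorphic for $|\zeta|<0.8$ and tends to zero uniformly as $r\to0$. In particular $Z$ is Lipschitz on $I_{1/2}\times I$.

Let $\vartheta=\frac18$ and $0<\rho<\frac1{16}$. Take a real $\chi\in C_c^\infty(Q_\rho)$ equal to $1$ on $Q_{\rho/2}$. Define
\[
A(Y,\lambda)=\frac1{2\pi i}\Big(\pv\int_I\frac{1+\lambda\chi_\Gamma(\Gamma',t)}{\Delta Y}\,d\Gamma'-\Phi(Y)\Big)+g(Y,t).
\]
The integral is the Cauchy integral of the $C^\vartheta$ density $(1+\lambda\chi_\Gamma)/Y_\Gamma$ along the curve $Y$. By the Plemelj-Privalov theorem, $A$ maps a fixed neighborhood of $(\Gamma,0)$ in $L^\infty_tC^{1,\vartheta}(\bar I)\times\mathbb C$ boundedly into $L^\infty_tC^\vartheta(\bar I_{1/2})$. Its values at each point are holomorphic in $(Y,\lambda)$, so $A$ is a holomorphic map. When $g=0$, its derivative in $Y$ at $(\Gamma,0)$ acts on compactly supported functions as $\frac i2|D|$.

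For small real $\lambda$, the function $y_\lambda(\Gamma,t)=Z(\Gamma+\lambda\chi,t)-Z(\Gamma,t)$ is supported in $Q_\rho$. A change of variables shows that $\cL y_\lambda=N(y_\lambda,\lambda)$ on $I_{1/2}\times I$, where
\[
N(y,\lambda)=A(Z+y,\lambda)-A(Z,0)-\tfrac i2|D|y+\frac{\lambda\chi_t}{1+\lambda\chi_\Gamma}\,\partial_\Gamma\overline{(Z+y)} .
\]
The undetermined function of $t$ cancels in this difference. Let $\psi\in C_c^\infty(I_{1/2})$ equal $1$ on $I_{1/4}$, and let $\psi_\rho(\Gamma)=\psi(\Gamma/(4\rho))$. Then $y_\lambda$ is a fixed point of
\[
\mathcal T(y,\lambda)=\psi_\rho\,\cL^{-1}\Big[\psi N(y,\lambda)-(1-\psi)\tfrac i2|D|y\Big].
\]

We regard $\mathcal T$ as a real analytic map on the space of functions in $L^\infty_tC^{1,\vartheta}$ that are supported in $|\Gamma|\le2\rho$. By the Schauder estimate for the Poisson semigroup, $\cL^{-1}$ is bounded from $L^\infty_tC^\vartheta$ to $L^\infty_tC^{1,\vartheta}$. Multiplication by $\psi_\rho$ has norm $O(\rho^{-1-\vartheta})$. The map $y\mapsto(1-\psi)|D|y$ has norm $O(\rho^2)$, because $\|y\|_{L^1}\lesssim\rho^2\|y_\Gamma\|_\infty$. Finally, $D_yN(0,0)\to0$ as $r\to0$. Choosing $\rho$ and then $r$ small, we get $\|D_y\mathcal T(0,0)\|\le\frac12$.

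Since $\mathcal T(0,0)=0$, the analytic implicit function theorem gives a unique small fixed point, depending analytically on $\lambda$. As $\vartheta<\frac14$, we have $y_\lambda\to0$ in our space when $\lambda\to0$, so this fixed point is $y_\lambda$. On $Q_{\rho/2}$ we have $y_\lambda=Z(\Gamma+\lambda,t)-Z(\Gamma,t)$. This gives the required bounds on $\partial_\Gamma^kZ$ for a.e.\ $t$, and by continuity for all $t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} {\sc S.~B. Angenent}, {\em Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A, 115 (1990), pp.~91--107.

\bibitem{BL} {\sc C.~Bardos and D.~Lannes}, {\em Mathematics for 2d interfaces}, arXiv:1005.5329.

\bibitem{BLT} {\sc C.~Bardos, J.~S. Linshiz, and E.~S. Titi}, {\em Global regularity and convergence of a Birkhoff-Rott-$\alpha$ approximation of the dynamics of vortex sheets of the 2D Euler equations}, Comm. Pure Appl. Math., 63 (2010), pp.~697--746.

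\bibitem{Be} {\sc M.~A. Berger}, {\em Hamiltonian dynamics generated by Vassiliev invariants}, J. Phys. A, 34 (2001), pp.~1363--1374.

\bibitem{BK} {\sc A.~B\"ottcher and Yu.~I. Karlovich}, {\em Carleson Curves, Muckenhoupt Weights, and Toeplitz Operators}, Birkh\"auser, Basel, 1997.

\bibitem{CO} {\sc R.~E. Caflisch and O.~F. Orellana}, {\em Singular solutions and ill-posedness for the evolution of vortex sheets}, SIAM J. Math. Anal., 20 (1989), pp.~293--307.

\bibitem{CF} {\sc R.~R. Coifman and C.~Fefferman}, {\em Weighted norm inequalities for maximal functions and singular integrals}, Studia Math., 51 (1974), pp.~241--250.

\bibitem{Da} {\sc G.~David}, {\em Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe}, Ann. Sci. \'Ecole Norm. Sup. (4), 17 (1984), pp.~157--189.

\bibitem{De} {\sc J.-M. Delort}, {\em Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc., 4 (1991), pp.~553--586.

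\bibitem{DR} {\sc J.~Duchon and R.~Robert}, {\em Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations, 73 (1988), pp.~215--224.

\bibitem{Ev} {\sc L.~C. Evans}, {\em Quasiconvexity and partial regularity in the calculus of variations}, Arch. Rational Mech. Anal., 95 (1986), pp.~227--252.

\bibitem{KL} {\sc V.~Kamotski and G.~Lebeau}, {\em On 2D Rayleigh-Taylor instabilities}, Asymptot. Anal., 42 (2005), pp.~1--27.

\bibitem{KM} {\sc J.~Kristensen and G.~Mingione}, {\em The singular set of Lipschitzian minima of multiple integrals}, Arch. Ration. Mech. Anal., 184 (2007), pp.~341--369.

\bibitem{Le} {\sc G.~Lebeau}, {\em R\'egularit\'e du probl\`eme de Kelvin-Helmholtz pour l'\'equation d'Euler 2d}, ESAIM Control Optim. Calc. Var., 8 (2002), pp.~801--825.

\bibitem{Mo} {\sc D.~W. Moore}, {\em The spontaneous appearance of a singularity in the shape of an evolving vortex sheet}, Proc. R. Soc. Lond. A, 365 (1979), pp.~105--119.

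\bibitem{MS} {\sc S.~M\"uller and V.~\v Sver\'ak}, {\em Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. (2), 157 (2003), pp.~715--742.

\bibitem{SSBF} {\sc C.~Sulem, P.-L. Sulem, C.~Bardos, and U.~Frisch}, {\em Finite time analyticity for the two- and three-dimensional Kelvin-Helmholtz instability}, Comm. Math. Phys., 80 (1981), pp.~485--516.

\bibitem{W1} {\sc S.~Wu}, {\em Recent progress in mathematical analysis of vortex sheets}, in Proceedings of the International Congress of Mathematicians, Vol. III (Beijing, 2002), pp.~233--242; arXiv:math/0304399.

\bibitem{W2} {\sc S.~Wu}, {\em Mathematical analysis of vortex sheets}, Comm. Pure Appl. Math., 59 (2006), pp.~1065--1206.

\end{thebibliography}

\end{document}
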